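# Embedding calculus in codimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Taylor tower of embedding calculus in handle codimension two, at embeddings whose meridians bound framed discs in the complement. In dimension 4 we prove that the entire failure of convergence is killed by adding one copy of $S^2\times S^2$ for each 2-handle. In higher dimensions we prove that there is no failure. As an application, we obtain a finiteness theorem for the homotopy groups of stable diffeomorphism groups of simply connected spin 4-manifolds.

## 1. Introduction

The subject of this paper is embedding calculus in the first codimension not covered by its convergence theorem. In dimension 4 this is the codimension of surfaces, and control over families of surfaces gives control over families of diffeomorphisms.

For a closed 4-manifold $M$, let $M_g$ be the complement of an open disc in $M\# g(S^2\times S^2)$. Let $\mathfrak S$ be the group of finitely supported permutations of the $S^2\times S^2$ summands.

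**Theorem A.** *Let $M$ be a closed, simply connected, smooth spin 4-manifold and let $j\ge1$. Then*
$$\operatorname{colim}_g\ \pi_j\mathrm{Diff}_\partial(M_g)$$
*is a finitely generated $\mathbb Z[\mathfrak S]$-module. The image in it of each $\pi_j\mathrm{Diff}_\partial(M_g)$ is a finitely generated abelian group.*

Before stabilisation, such groups can have infinite rank [Ba, AR]. In high dimensions, finiteness theorems are due to Kupers [Ku] and Bustamante–Krannich–Kupers [BKK]. Their proofs use the comparison map of Goodwillie–Weiss,
$$\mathrm{Emb}(P,N)\longrightarrow T_\infty\mathrm{Emb}(P,N),$$
which is a weak equivalence in handle codimension at least 3 [GW, GK]. This excludes 2-handles in 4-manifolds. Knudsen and Kupers [KnK] showed that convergence does fail in dimension 4, because the tower cannot see exotic smooth structures. We show that, for 2-handles, a fixed finite stabilisation repairs the failure in all degrees at once.

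Let $P$ be a compact $d$-manifold built from a collar on $\partial_0P\subset\partial P$ by attaching handles of index at most $d-2$. Let $N$ be a connected $d$-manifold. Embeddings $P\to N$ are required to extend a fixed embedding $\partial_0P\to\partial N$.

An embedding $e$ with complement $X$ is **$\pi_1$-negligible** if $\pi_1X\to\pi_1N$ is injective. It is **negligible** if the map of frame bundles $\mathrm{Fr}(X)\to\mathrm{Fr}(N)$ is injective on fundamental groups, which is a stronger condition. For simply connected $X$, it says that $N$ is spin if $X$ is. Writing $\mathrm{Emb}^0$ for the space of $\pi_1$-negligible embeddings, we define the **error term**
$$\mathcal E(P,N)=\operatorname{hofib}_e\big(\mathrm{Emb}^0(P,N)\to T_\infty\mathrm{Emb}(P,N)\big).$$
Put $W_{g,1}=D^4\# g(S^2\times S^2)$, and write $\natural$ for boundary connected sum along a disc away from $\partial_0P$.

**Theorem B.** *Let $d=4$, let $P$ have $r$ handles of index 2, and suppose $\partial N\neq\partial_0P$. If $e$ is negligible, then*
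$$\mathcal E(P,N)\longrightarrow\mathcal E(P,N\natural W_{r,1})$$
*is null-homotopic. In particular,*
$$\operatorname{hocolim}_g\mathrm{Emb}(P,N\natural W_{g,1})\longrightarrow\operatorname{hocolim}_gT_\infty\mathrm{Emb}(P,N\natural W_{g,1})$$
*is a weak equivalence between the path components of $e$.*

There is no hypothesis on $\pi_1N$. For a connected surface we have $r=1$, with the following consequence.

**Corollary C.** *Let $M$ be a closed, simply connected, smooth 4-manifold. Let $\Sigma\subset M_0$ be a closed connected surface that is not characteristic and has simply connected complement. For every $j\ge1$, with base points at the inclusion:*

1. *The kernel of $\pi_j\mathrm{Emb}(\Sigma,M_0)\to\pi_jT_\infty\mathrm{Emb}(\Sigma,M_0)$ maps trivially to $\pi_j\mathrm{Emb}(\Sigma,M_1)$.*
2. *The image of $\pi_jT_\infty\mathrm{Emb}(\Sigma,M_0)$ in $\pi_jT_\infty\mathrm{Emb}(\Sigma,M_1)$ lifts to $\pi_j\mathrm{Emb}(\Sigma,M_1)$.*
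3. *The image of $\pi_j\mathrm{Emb}(\Sigma,M_0)\to\pi_j\mathrm{Emb}(\Sigma,M_1)$ is finitely generated.*

This is a counterpart for families of the theorem of Auckly–Kim–Melvin–Ruberman–Schwartz [AKMRS] that homologous surfaces of this kind and of equal genus become isotopic after one stabilisation. Some stabilisation has to be expected. A topological isotopy class can contain infinitely many smooth isotopy classes of spheres [AKMR], while the tower depends only on formal smooth data [KnK, Theorem 3.18]. In higher dimensions none is needed.

**Theorem D.** *If $d\ge5$ and $e$ is negligible, then $\mathcal E(P,N)$ is weakly contractible.*

The closest earlier result is due to Krannich and Kupers [KrK2]. They prove convergence for $d\ge5$ when the moving boundary of $P$ has the same tangential 2-type as $P$. That is a condition on $P$ alone, and under it they also obtain surjectivity on path components, which we do not address. Theorem D applies, for instance, to a tubular neighbourhood of $S^{d-2}\times\{*\}\subset S^{d-2}\times S^2$, where their condition fails. Recent work on stabilisation in dimension 4 [OPRW, GOP] compares smooth with topological isotopy. Theorem B instead compares a whole space of smooth embeddings with an object of homotopy theory.

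The proof of Theorem B has three steps.

- The error term does not change when a circle is deleted from $N$.
- It vanishes when the 2-handles have dual spheres in $\partial N$. This is the space-level light bulb trick, used in [KnK, §6.2.4] and developed by Kosanović–Teichner [KT].
- A stabilisation is a surgery on a null-homotopic circle. By the first step we may move that circle to a meridian, where the surgery creates a dual sphere.

Moving the surgery circle is a classical device of Wall. Studying the error term through its invariance under handle attachments is an idea of Krannich–Kupers [KrK1]. The deduction of Theorem A adapts the strategy of [Ku].

## 2. Preliminaries

This section recalls what we need from embedding calculus and gives a convenient model for the error term. Throughout, $d\ge4$, manifolds are smooth, and corners are rounded without comment. The target $N$ need not be compact. Limits and fibres of spaces are homotopy limits and homotopy fibres, and $[k]=\{0,\dots,k\}$.

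We write $N\setminus P$ for the closure of the complement. By isotopy extension, restriction to a compact codimension zero submanifold $P'\subset P$ is a fibration with fibre $\mathrm{Emb}(P\setminus P',N\setminus P')$.

### 2.1. Embedding calculus

For a compact $d$-manifold $L$ with $\partial_0L\subset\partial L$, write $\operatorname{hdim}L\le m$ if $L$ is built from a collar on $\partial_0L$ using handles of index at most $m$. The stages $T_l\mathrm{Emb}(L,N)$ are natural in both variables and have the following properties.

**(E1)** [We] If $U$ is the union of a collar and at most $l$ discs, then $\mathrm{Emb}(U,N)\simeq T_l\mathrm{Emb}(U,N)$.

**(E2)** [We] If $A_0,\dots,A_k\subset L$ are disjoint closed sets missing $\partial_0L$, and $k\ge l$, then
$$T_l\mathrm{Emb}(L,N)\simeq\lim_{\emptyset\ne S\subset[k]}T_l\mathrm{Emb}\Big(L-\bigcup_{i\in S}A_i,\ N\Big).$$

**(E3)** [GW, GK] If $\operatorname{hdim}L\le m\le d-3$, then $\mathrm{Emb}(L,N)\to T_l\mathrm{Emb}(L,N)$ is $(3-d+(l+1)(d-m-2))$-connected.

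**Lemma 2.1.** *The functor $T_l\mathrm{Emb}(L,-)$ is obtained by finitely many finite limits from functors $\mathrm{Emb}(U,-)$, where $U\subset L$ is the union of a collar and finitely many discs.*

*Proof.* Suppose the top handles have index $m>0$. Apply (E2), with each $A_i$ consisting of one parallel cocore from every top handle. This lowers the handle dimension. If $m=0$ and there are more than $l$ discs, apply (E2) with the $A_i$ among these discs. Finish with (E1). ∎

### 2.2. Convergent diagrams

A *diagram* is a functor $Z$ from the poset of finite subsets of $\{0,1,2,\dots\}$ to spaces. Put
$$R_kZ=\lim_{\emptyset\neq S\subset[k]}Z_S,\qquad R_\infty Z=\lim_kR_kZ.$$
For $z\in Z_\emptyset$, let $F_k(Z,z)$ be the fibre of $Z_\emptyset\to R_kZ$ over the image of $z$.

**Definition 2.2.** A diagram $Z$ *converges* if

(a) $Z_\emptyset\to R_\infty Z$ is a weak equivalence, and

(b) for all $z$ and all $j,k\ge0$, there is $k'\ge k$ such that $\pi_jF_{k'}(Z,z)\to\pi_jF_k(Z,z)$ is trivial.

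**Lemma 2.3.** *A diagram $Z$ converges in each of the following cases.*

1. *For every $k$, the map of cubes $(Z_S\to Z_{S\cup\{k+1\}})_{S\subset[k]}$ has a left inverse up to natural homotopy.*
2. *$Z$ is a finite limit of convergent diagrams.*
3. *$Z$ maps to a convergent diagram $Z'$, and the diagram of fibres over each point of $Z'_\emptyset$ converges.*
4. *$Z$ maps to a tower of convergent diagrams $Z^l$, and for each $S$ the connectivity of $Z_S\to Z^l_S$ tends to infinity with $l$.*

*Proof.* (1) Put $Z^+_S=Z_{S\cup\{k+1\}}$. Then $R_{k+1}Z$ is the pullback of $R_kZ\to R_kZ^+\leftarrow Z^+_\emptyset$. The left inverse gives a map $R_{k+1}Z\to Z^+_\emptyset\to Z_\emptyset$. Its precomposite with $Z_\emptyset\to R_{k+1}Z$ is homotopic to the identity. Its postcomposite with $Z_\emptyset\to R_kZ$ is homotopic to the projection. So the tower is interleaved with the constant tower $Z_\emptyset$, which gives (a).

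For (b), $F_{k+1}Z$ is the fibre of $F_kZ\to F_kZ^+$, and this map has a left inverse. Hence $F_{k+1}Z\to F_kZ$ is trivial on every $\pi_j$.

(2) and (3) Condition (a) follows because limits commute with limits and fibres. For (b), take a fibre sequence $F'\to F\to F''$ of towers of pointed spaces. The long exact sequence shows that (b) passes from $F,F''$ to $F'$, and from $F',F''$ to $F$. This proves (3). It also handles pullbacks, which fibre over a product with fibre a loop space.

(4) Condition (a) follows by commuting limits. For (b), fix $j,k$ and choose $l$ with $\pi_jF_kZ\cong\pi_jF_kZ^l$. Any $k'$ that works for $Z^l$ then works for $Z$. ∎

### 2.3. Puncturing the top handles

We use a version of Goodwillie's punctured knot model. Let $P$ be as in the introduction. Write $P=P^-\cup Q$, where $\operatorname{hdim}P^-\le d-3$ and $Q=\bigsqcup_rD^{d-2}\times D^2$ consists of the top handles.

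Choose disjoint closed discs $b_0,b_1,\dots$ in the interior of $D^{d-2}$. Obtain $P_S$ from $P$ by deleting $\operatorname{int}(b_i)\times D^2$ from every top handle, for each $i\in S$. Then $\operatorname{hdim}P_S\le d-3$ whenever $S\ne\emptyset$. Write $R_k(P,N)$ and $F_k(P,N)$ for the spaces associated with the diagram $S\mapsto\mathrm{Emb}(P_S,N)$ and the point $e$.

**Lemma 2.4.** *There is an equivalence $T_\infty\mathrm{Emb}(P,N)\simeq R_\infty(P,N)$ under $\mathrm{Emb}(P,N)$, natural in $N$.*

*Proof.* By (E3), then commuting limits, then (E2),
$$R_\infty(P,N)\simeq\lim_k\lim_{\emptyset\ne S\subset[k]}\lim_lT_l\mathrm{Emb}(P_S,N)\simeq\lim_l\lim_k\lim_{\emptyset\ne S\subset[k]}T_l\mathrm{Emb}(P_S,N)\simeq\lim_lT_l\mathrm{Emb}(P,N).\quad∎$$

For $f\in\mathrm{Emb}(P,N)$, put $X_f=N\setminus f(P)$. The *meridians* of $f$ are the $r$ circles $f(0\times\partial D^2)$. The manifold $N$ arises from $X_f$ by attaching 2-handles along the meridians, followed by handles of higher index. Hence $f$ is $\pi_1$-negligible exactly when its meridians are null-homotopic in $X_f$. Also, $N\setminus f(P_S)$ is $X_f$ with 2-handles attached along $|S|$ parallel copies of each meridian.

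**Notation 2.5.** For $e$ $\pi_1$-negligible, $Y(P,N)$ denotes either of the following objects:

- the pointed homotopy type $\mathcal E(P,N)$;
- the pro-group $(\pi_jF_k(P,N))_k$, for a fixed $j\ge1$.

Both are functors of $N$ for embeddings compatible with $e$. Embeddings isotopic relative to $e(P)$ induce the same map. We call $Y$ *trivial* if it is weakly contractible, respectively pro-trivial.

**Lemma 2.6.** *There is an isomorphism $Y(P,N)\cong Y(Q,N\setminus e(P^-))$, natural in $N$.*

*Proof.* The diagram $\mathrm{Emb}(P_S,N)$ fibres over the constant diagram $\mathrm{Emb}(P^-,N)$, with fibre $\mathrm{Emb}(Q_S,N\setminus e(P^-))$. Passing to this fibre changes neither the complement nor the meridians. ∎

## 3. Two properties of the error term

In this section we show that $Y$ is insensitive to submanifolds of codimension at least 3, and that it is trivial in the presence of dual spheres in the boundary.

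### 3.1. Deleting submanifolds

The first result is related to the theorem of Tillmann and Weiss on complements in codimension at least 3 [TW].

**Proposition 3.1.** *Let $X$ be a $d$-manifold. Suppose $X_S$ is obtained from $X$ by attaching, for each $i\in S$, a finite family of 2-handles along circles that are null-homotopic in $X$, all attaching regions being disjoint. Let $\operatorname{hdim}L\le d-3$, with $\partial_0L$ embedded in $\partial X$ away from these regions. Then the diagram $S\mapsto\mathrm{Emb}(L,X_S)$ converges.*

*Proof.* First consider $S\mapsto X_S$. The null-homotopies define a retraction of the handles indexed by $k+1$ into $X$. This gives retractions $X_{S\cup\{k+1\}}\to X_S$, natural in $S\subset[k]$. So $X_S$ converges by Lemma 2.3(1). By Lemma 2.3(3), so does $\mathrm{Fr}(X_S)$, since its diagrams of fibres are constant.

Next let $U$ consist of a collar and $n$ discs. We show by induction on $n$ that $\mathrm{Emb}(U,X_S)$ converges. For $n=0$ the spaces are contractible. Otherwise forget the last disc, leaving $U'$. The diagram of fibres over $z\in\mathrm{Emb}(U',X)$ is $\mathrm{Fr}(X_S\setminus z(U'))$. The attaching circles remain null-homotopic in $X\setminus z(U')$, so this diagram converges by the first paragraph. Lemma 2.3(3) completes the induction.

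Lemmas 2.1 and 2.3(2) now show that $T_l\mathrm{Emb}(L,X_S)$ converges for every $l$. Conclude by (E3) and Lemma 2.3(4). ∎

**Proposition 3.2.** *Let $e$ be $\pi_1$-negligible. Let $L\subset N$ be a compact codimension zero submanifold disjoint from $e(P)$, with $\operatorname{hdim}L\le d-3$ relative to $L\cap\partial N$. Then $Y(P,N\setminus L)\to Y(P,N)$ is an isomorphism.*

*Proof.* Consider the diagram $Z_S=\mathrm{Emb}(P_S\sqcup L,N)$. Let $Z^0_\emptyset\subset Z_\emptyset$ be the preimage of $\mathrm{Emb}^0(P,N)$.

The diagram $Z$ fibres over the constant diagram $\mathrm{Emb}(L,N)$, with fibre $\mathrm{Emb}(P_S,N\setminus L)$. Deleting $L$ does not change fundamental groups, so $Z_\emptyset^0$ meets this fibre in $\mathrm{Emb}^0(P,N\setminus L)$. Therefore $F_kZ\simeq F_k(P,N\setminus L)$, and the fibre of $Z^0_\emptyset\to R_\infty Z$ over the base point is $\mathcal E(P,N\setminus L)$.

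The diagram $Z$ also fibres over $\mathrm{Emb}(P_S,N)$. Over $f\in\mathrm{Emb}^0(P,N)$, the diagram of fibres is $\mathrm{Emb}(L,N\setminus f(P_S))$, which converges by Proposition 3.1. Condition (a) for all such $f$ says that
$$\begin{array}{ccc}Z^0_\emptyset&\longrightarrow&R_\infty Z\\ \downarrow&&\downarrow\\ \mathrm{Emb}^0(P,N)&\longrightarrow&R_\infty(P,N)\end{array}$$
is homotopy Cartesian. Taking horizontal fibres proves the claim for $\mathcal E$.

Condition (b) for $f=e$ says that the fibres of $F_k(P,N\setminus L)\to F_k(P,N)$ have pro-trivial $\pi_j$ for all $j\ge0$. The long exact sequence proves the claim for the pro-groups. ∎

### 3.2. The light bulb trick

Now let $P=Q$, so that $\partial_0Q=\bigsqcup_rS^{d-3}\times D^2$. A *system of boundary duals* consists of $r$ disjoint embedded 2-spheres in $\partial N$ with trivial normal bundles. The $i$th sphere must meet the $i$th attaching sphere $S^{d-3}\times0$ transversely in one point and miss the others.

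**Proposition 3.3.** *If there is a system of boundary duals, then $Y(Q,N)$ is trivial.*

*Proof.* Attach 3-handles to $N$ along the duals. Call their union $h$ and the resulting manifold $N^+$. Put $H=Q\cup h$ and $H_S=Q_S\cup h$, with $\partial_0H=H\cap\partial N^+$. The diagram $\mathrm{Emb}(H_S,N^+)$ fibres over the constant diagram $\mathrm{Emb}(h,N^+)$, with fibre $\mathrm{Emb}(Q_S,N)$. So it suffices to show that $\mathrm{Emb}(H_S,N^+)$ converges.

Each 3-handle $D^3\times D^{d-3}$ meets $Q$ in $D^2\times D^{d-3}$, where $D^2\subset\partial D^3$ is a disc. Writing $D^3\cong D^2\times[0,1]$, we may identify each component of $H$ with $D^{d-2}\times D^2$, keeping the punctures $b_i\times D^2$. Under this identification, $\partial_0H$ becomes $D_-\times D^2$ for a hemisphere $D_-\subset\partial D^{d-2}$.

Fix $k$. Push the opposite hemisphere inwards along an arc that avoids $b_0,\dots,b_k$, until it has passed over $b_{k+1}$. This gives an isotopy of self-embeddings $\varphi_t$ of $H$ with $\varphi_0=\mathrm{id}$. It is fixed near $\partial_0H$ and near the punctures indexed by $[k]$. For every $S\subset[k]$ it satisfies
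$$\varphi_t(H_S)\subset H_S,\qquad\varphi_1(H_S)\subset H_{S\cup\{k+1\}}.$$
Precomposition with $\varphi_1$ is the left inverse required by Lemma 2.3(1). ∎

## 4. Convergence in codimension two

We now prove Theorems B and D and Corollary C. For the two theorems, Lemma 2.6 lets us assume $P=Q$. Write $X=X_e$.

Choose disjoint discs $m_1,\dots,m_r\subset\partial N$, where $m_i$ is a slightly enlarged normal disc to the $i$th attaching sphere. The circle $\mu_i=\partial m_i$ lies in $X$. Give it the normal framing in $\partial N$ determined by $m_i$.

A trivialisation of $TN|_{m_i}$ lifts $\mu_i$ to a loop $\ell_i$ in $\mathrm{Fr}(X)$. This loop is null-homotopic in $\mathrm{Fr}(N)$. Since $e$ is negligible, *$\ell_i$ is null-homotopic in $\mathrm{Fr}(X)$*.

### 4.1. Proof of Theorem D

Project null-homotopies of the $\ell_i$ to discs $\Delta_i\subset X$ bounded by the $\mu_i$. As $d\ge5$, we may take these discs to be neatly embedded and disjoint. By construction $TN$ is trivial over the sphere $\Delta_i\cup m_i$. So the obstruction in $\pi_1\mathrm{SO}(d-2)=\mathbb Z/2$ to extending the framing of $\mu_i$ over $\Delta_i$ vanishes.

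Let $L$ be a tubular neighbourhood of the $\Delta_i$. Then $\operatorname{hdim}L\le2\le d-3$. The part of $m_i$ outside $L$, together with a parallel copy of $\Delta_i$, is a framed sphere in $\partial(N\setminus L)$. These spheres form a system of boundary duals. Propositions 3.2 and 3.3 give
$$\mathcal E(Q,N)\simeq\mathcal E(Q,N\setminus L)\simeq *.\qquad∎$$

### 4.2. Proof of Theorem B

We prove that $Y(Q,N)\to Y(Q,N\natural W_{r,1})$ is trivial for both meanings of $Y$.

Let $c$ be a framed link in the interior of $X$, with tubular neighbourhood $\nu c$, and let $N_c$ be the result of surgery on it. Since $\operatorname{hdim}(\nu c)\le1=d-3$, Proposition 3.2 defines a map
$$\sigma_c\colon Y(Q,N)\xleftarrow{\ \cong\ }Y(Q,N\setminus\nu c)\longrightarrow Y(Q,N_c).$$
If $c$ and $c'$ are isotopic as framed links in $X$, then some diffeomorphism of $N$ fixing $e(Q)$ and $\partial N$ carries one to the other. Hence $\sigma_c$ is trivial if and only if $\sigma_{c'}$ is.

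Suppose $c$ is obtained by pushing a framed link $\lambda\subset\partial N-e(Q)$ into a collar. Shrinking $N$ along this collar gives an embedding $N\to N\setminus\nu c$. Its composite with the inclusion into $N$ is isotopic to the identity relative to $e(Q)$. Thus $\sigma_c$ is induced by the resulting embedding $N\to N_c$.

This embedding extends over the manifold $N^\lambda$ obtained by attaching 2-handles along $\lambda$. Indeed, each surgery glues in $D^2\times S^2$, and its inner half $D^2\times D^2$ supplies the handle. So $\sigma_c$ factors through $Y(Q,N^\lambda)$.

We apply this to two links.

- Let $\lambda=\mu_1\cup\dots\cup\mu_r$, with pushed-in link $c$. In $\partial N^\lambda$, the discs $m_i$ and parallel copies of the cores of the new handles form a system of boundary duals. By Proposition 3.3, $\sigma_c$ is trivial.
- Let $\lambda_0$ be the boundary of $r$ disjoint small discs at the site of the boundary connected sum, framed by these discs, with pushed-in link $c_0$. Then $N\to N_{c_0}$ is the standard inclusion $N\to N\natural W_{r,1}$. So $\sigma_{c_0}$ is the stabilisation map.

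It remains to see that $c$ and $c_0$ are isotopic in $X$. By general position, the isotopy class of a framed link in a 4-manifold is determined by the free homotopy classes of the loops in the frame bundle given by its tangent vectors and normal frames.

For the $i$th component of $c$, this loop is obtained from $\ell_i$ by one full rotation in the tangent plane of $m_i$. A component of $c_0$ has the same description in terms of its small disc. In both cases the loop being rotated is null-homotopic in $\mathrm{Fr}(X)$. Since $X$ is connected, the resulting loops are freely homotopic, possibly after reflecting normal frames of $c_0$. Such reflections do not affect the surgery. Hence $\sigma_{c_0}$ is trivial.

Finally, $e$ remains negligible in every $N\natural W_{g,1}$. So the homotopy colimit of the error terms is weakly contractible, which gives the last assertion. ∎

**Remark 4.1.** If $e$ is only $\pi_1$-negligible, the same argument applies with some components of $\lambda_0$ given framing 1. The conclusion then holds with the corresponding summands replaced by the nontrivial $S^2$-bundle over $S^2$.

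The pro-group version of the argument yields a statement about a finite stage.

**Proposition 4.2.** *In the situation of Theorem B, for each $j\ge1$ there is $k<\infty$ such that the kernel of $\pi_j\mathrm{Emb}(P,N)\to\pi_jR_k(P,N)$ maps trivially to $\pi_j\mathrm{Emb}(P,N\natural W_{r,1})$.*

*Proof.* Choose $k$ so that $\pi_jF_k(P,N)\to\pi_jF_0(P,N\natural W_{r,1})$ is trivial. The kernel in question is the image of $\pi_jF_k(P,N)$. ∎

**Lemma 4.3.** *Let $\Gamma$ be a group of diffeomorphisms of $N$ fixing $e(P)$. Let $\mathcal C$ be a class of groups with $\Gamma$-action, closed under invariant subgroups, quotients and extensions. Suppose $\mathcal C$ contains $\pi_j\mathrm{Fr}(N\setminus U)$ for all $j\ge1$ and all finite unions of disjoint discs $U\subset e(P)$, with base points in $e(P)$. Then $\pi_jR_k(P,N)\in\mathcal C$ for all $j\geq1$ and $k<\infty$.*

*Proof.* The property that all $\pi_j$ with $j\ge1$ lie in $\mathcal C$ passes to total spaces of fibrations and to finite limits of pointed spaces. Forgetting discs one at a time, it holds for embedding spaces of discs. By Lemma 2.1 it holds for $T_l\mathrm{Emb}(P_S,N)$. By (E3) it holds for $\mathrm{Emb}(P_S,N)$ when $S\ne\emptyset$. Hence it holds for $R_k(P,N)$. ∎

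### 4.3. Proof of Corollary C

Let $P$ be a tubular neighbourhood of $\Sigma$, with a handle decomposition having one 2-handle. If the complement is spin, then $w_2(M)$ is either zero or dual to $\Sigma$. The second case is excluded, so $P\subset M_0$ is negligible.

The manifold $P_S$ is a disc bundle over a punctured surface $\Sigma_S$, and the proof of Lemma 2.4 applies to $\Sigma$ as well. The fibre of $\mathrm{Emb}(P_S,N)\to\mathrm{Emb}(\Sigma_S,N)$ over an embedding of $\Sigma$ is a space of isomorphisms between normal bundles over $\Sigma_S$. This is a space of sections, so its diagram satisfies $Z_\emptyset\simeq R_kZ$ for $k\ge1$. Therefore $P$ and $\Sigma$ have the same error term. Statements (1) and (2) follow from Theorem B and the long exact sequence of homotopy groups.

For (3), apply Lemma 4.3 to the class of polycyclic groups, with $\Gamma$ trivial. By Proposition 4.2, the image of $\pi_j\mathrm{Emb}(P,M_0)$ in $\pi_j\mathrm{Emb}(P,M_1)$ is a subquotient of $\pi_jR_k(P,M_0)$, so it is polycyclic. Over the component of the inclusion, $\mathrm{Emb}(P,M_0)\to\mathrm{Emb}(\Sigma,M_0)$ is a principal fibration for the gauge group of the normal bundle. All homotopy groups of this gauge group, including $\pi_0$, are polycyclic. Statement (3) follows. ∎

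## 5. Diffeomorphism groups

In this section we prove Theorem A. Put $W_\infty=\bigcup_gW_{g,1}$ and $D=\operatorname{colim}_g\mathrm{Diff}_\partial(W_{g,1})$. The intersection form of $W_\infty$ is a sum $\bigoplus_{i\ge1}H_i$ of hyperbolic planes.

Let $G=\operatorname{colim}_g\mathrm O_{g,g}(\mathbb Z)$ be the group of isometries that fix almost all summands. It contains $\mathfrak S$. Write $G_{>g}$ and $\mathfrak S_{>g}$ for the subgroups fixing $H_1,\dots,H_g$. We use two known results.

**(D1)** [Sa, Theorem 3.7], [OP, Corollary C]. The action on homology is an isomorphism $\pi_0D\cong G$.

**(D2)** [GRW, Theorem 1.5]. The space $BD$ has the homology of a path component of $\Omega^\infty\mathrm{MTSpin}(4)$. In particular, its homology groups are finitely generated.

### 5.1. Small modules

Call a $G$-module *admissible* if each element is fixed by some $G_{>g}$. Define admissible $\mathfrak S$-modules in the same way. We need two facts about a finitely generated admissible $\mathbb Z[\mathfrak S]$-module $V$.

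**(S1)** Every submodule of $V$ is finitely generated.

**(S2)** The FI-module $g\mapsto V^{\mathfrak S_{>g}}$ is finitely generated. In particular, each of these groups is finitely generated.

To see these, write $V$ as the colimit of a finitely generated FI-module with injective structure maps. Then (S1) is the Noetherian property of FI-modules [CEFN]. By Nagpal's shift theorem [Na], the FI-module embeds in a finitely generated one that is filtered by induced modules. An FI-module with such a filtration coincides in degree $g$ with the $\mathfrak S_{>g}$-invariants of its colimit. So (S2) also follows from the Noetherian property.

**Definition 5.1.** A $G$-module is *basic* if it is admissible and finitely generated over $\mathbb Z[\mathfrak S]$. A group with $G$-action is *small* if it has a finite $G$-invariant subnormal series with basic quotients.

By (S1), small groups are closed under invariant subgroups, quotients and extensions. The first part of the next lemma is a variant of an argument of Kupers and Miller [KM].

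**Lemma 5.2.**

1. *Let $G$ act on a simply connected space in the homotopy category. Its homotopy groups are all small if and only if its homology groups are.*
2. *If $V$ is a small $G$-module, then every $H_i(G;V)$ is finitely generated.*

*Proof.* (1) By Serre's argument, it suffices to show that $\otimes$, $\operatorname{Tor}$ and $H_i(K(-,n))$ send basic modules to basic modules. They preserve admissibility because they commute with filtered colimits.

By (S1), a basic module $V$ has a resolution over $\mathbb Z[\mathfrak S]$ by finite sums of permutation modules $\mathbb Z[\mathfrak S/\mathfrak S_{>g}]$. A tensor product of two such modules is finitely generated. With (S1), this settles $\otimes$ and $\operatorname{Tor}$. The Dold–Kan correspondence presents $K(V,n)$ as the realisation of a simplicial space whose terms are $K(F,1)$, with $F$ a finite sum of these permutation modules. Since $H_q(K(F,1))=\Lambda^qF$ is finitely generated, the associated spectral sequence settles the last case.

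(2) We may assume $V$ is basic. The groups $V_g=V^{G_{>g}}$ form a coefficient system for the groups $\mathrm O_{g,g}(\mathbb Z)$, with colimit $V$. By (S2) and the Noetherian property, its underlying FI-module is finitely generated. Hence the system has finite degree, and $H_i(\mathrm O_{g,g}(\mathbb Z);V_g)$ is independent of $g$ for large $g$ [RWW, §§4.4, 5.4]. These groups are finitely generated, because $V_g$ is finitely generated and arithmetic groups are of type $FP_\infty$ [BS]. ∎

### 5.2. Stable embedding spaces

Given $N$, put $N_\infty=N\natural W_\infty$. The group $D$ acts on $N_\infty$ fixing $N$.

**Proposition 5.3.** *Let $N$ be a compact simply connected 4-manifold with $\partial N\ne\partial_0P$, and let $e\colon P\to N$ be negligible. Then $\pi_j(\mathrm{Emb}(P,N_\infty),e)$ is small for every $j\ge1$.*

*Proof.* Apply Proposition 4.2 to the noncompact manifold $N_\infty$. It gives $k$ such that any class $x\in\pi_j\mathrm{Emb}(P,N_\infty)$ that dies in $R_k(P,N_\infty)$ also dies in $\mathrm{Emb}(P,N_\infty\natural W_{r,1})$.

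By compactness, such an $x$ is represented in some $N\natural W_{g,1}$ and dies in $N\natural W_{g,1}\natural W_{r,1}$. The last manifold embeds in $N_\infty$, extending the inclusion of $N\natural W_{g,1}$ up to isotopy relative to $e(P)$. So $x$ is trivial. Thus $\pi_j\mathrm{Emb}(P,N_\infty)$ injects equivariantly into $\pi_jR_k(P,N_\infty)$.

The complement of finitely many discs in $N_\infty$ is simply connected and has small homology groups. By Lemma 5.2(1), it and its frame bundle have small homotopy groups. Lemma 4.3 shows that $\pi_jR_k(P,N_\infty)$ is small. ∎

### 5.3. Proof of Theorem A

We first show that $V=\pi_jD$ is small for every $j\ge1$.

Suppose a compact family of diffeomorphisms is the identity on the summands indexed by a cofinite set $I$. Those summands and a thin boundary collar contain a copy of $W_\infty$ disjoint from the support of the family. By (D1), the class of the family is fixed by every element of $G$ supported on $\bigoplus_{i\in I}H_i$. In particular, $V$ is admissible.

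**Step 1: $V/V^G$ is basic.** Let $V_i\subset V$ consist of the elements fixed by the transposition $(i\ n)$ for all sufficiently large $n$. The group $\mathfrak S$ permutes the subgroups $V_i$, and each element of $V$ lies in almost all of them. We obtain an $\mathfrak S$-equivariant map
$$V\longrightarrow\bigoplus_iV/V_i.$$
Its kernel is $V^{\mathfrak S}$. This equals $V^G$, because $V$ is admissible and every element of $G$ is $\mathfrak S$-conjugate into any given $G_{>g}$.

Let $P\subset W_\infty$ be the first summand, pushed into the interior except along a boundary disc $\partial_0P$. It is built from a collar and two 2-handles, and it is negligible. Restriction gives a $G_{>1}$-equivariant homomorphism
$$\delta\colon V\longrightarrow\pi_j\mathrm{Emb}(P,W_\infty).$$
By isotopy extension, an element of $\ker\delta$ is represented by a family that is the identity on $P$. By the observation above, it lies in $V_1$.

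Proposition 5.3, applied with $G_{>1}\cong G$, now shows that $V/V_1$ is finitely generated over $\mathbb Z[\mathfrak S_{>1}]$. Hence $\bigoplus_iV/V_i$ is a finitely generated admissible $\mathbb Z[\mathfrak S]$-module. By (S1), so is its submodule $V/V^G$.

**Step 2: $V^G$ is finitely generated.** By induction, assume that $\pi_iD$ is small for $1\le i<j$. Let $B'$ be the $j$th Postnikov truncation of $BD$. Its fundamental group is $G$, and its universal cover has small homology by Lemma 5.2(1). By Lemma 5.2(2) and the spectral sequence of the covering, $B'$ has finitely generated homology groups.

Since $\pi_{j+1}BD=V$, there is an exact sequence
$$H_{j+2}(B')\longrightarrow H_0(G;V)\longrightarrow H_{j+1}(BD).$$
So $H_0(G;V)$ is finitely generated, by (D2). There is also an exact sequence
$$H_1(G;V/V^G)\longrightarrow V^G\longrightarrow H_0(G;V).$$
Its left term is finitely generated by Step 1 and Lemma 5.2(2). Hence $V^G$ is finitely generated, and $V$ is small. This completes the induction.

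**Step 3: general $M$.** By Rokhlin's theorem, the classification of indefinite even forms, and Wall's stabilisation theorem [Wa], $M\#h(S^2\times S^2)$ is, for large $h$, a connected sum of copies of $S^2\times S^2$ and of $K3$ with one of its orientations. Thus $M_h$ is a disc with 2-handles attached [GS].

Let $P\subset M_\infty=\bigcup_gM_g$ be $M_h$, pushed into the interior except along a boundary disc. Its complement is a copy of $W_\infty$, and $M_\infty$ is spin, so $P$ is negligible. Isotopy extension gives a $G_{>h}$-equivariant exact sequence
$$\pi_jD\longrightarrow\operatorname{colim}_g\pi_j\mathrm{Diff}_\partial(M_g)\longrightarrow\pi_j\mathrm{Emb}(P,M_\infty).$$
The outer terms are small for $G_{>h}\cong G$, by Step 2 and Proposition 5.3. So the middle term is finitely generated over $\mathbb Z[\mathfrak S_{>h}]$, and hence over $\mathbb Z[\mathfrak S]$.

The image of $\pi_j\mathrm{Diff}_\partial(M_g)$ is fixed by $\mathfrak S_{>g}$. The middle term is therefore admissible, and each such image is finitely generated by (S2). ∎

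### 5.4. Further questions

Theorems B and D describe the Taylor limit only over components that contain a negligible embedding.

**Question 5.4.** Which path components of $T_\infty\mathrm{Emb}(P,N)$ are these?

The spin hypothesis in Theorem A enters in Step 3, where it makes $P$ negligible. We have not treated the non-spin case.

**Question 5.5.** Does Theorem A hold for all simply connected 4-manifolds?

The known obstructions to convergence at negligible embeddings come from exotic smooth phenomena, which suggests a last question.

**Question 5.6.** Does the analogue of Theorem D hold for locally flat embeddings in simply connected 4-manifolds, without stabilisation?
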